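# Localized States for the Schrödinger Operator with Quasi-periodic Potential in Any Dimension at Every Diophantine Frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+\lambda V(\theta+\Omega x)$ act in $\mathbb R^d$, where $V$ is a trigonometric polynomial on a torus of any dimension $\nu>d$, with a single non-degenerate minimum. We prove that, for every Diophantine $\Omega$, all large $\lambda$ and almost every $\theta$, the lower part of the spectrum is pure point and the eigenfunctions decay exponentially. No further frequencies are removed. Together with known results at high energies, this shows that localized and extended states coexist in every dimension. An explicit example is the eightfold optical quasicrystal. The proof is a multiscale analysis on the lattice of potential wells, in which resonances are counted with the help of a theorem of Ax on functional transcendence.

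## 1. Introduction

The object of this paper is the operator
$$H_\theta=-\Delta+\lambda V(\theta+\Omega x)\tag{1.1}$$
in $L^2(\mathbb R^d)$, $d\ge1$. Here $V$ is a real trigonometric polynomial on $\mathbb T^\nu=\mathbb R^\nu/2\pi\mathbb Z^\nu$, $\nu>d$, and $\Omega$ is a real $\nu\times d$ matrix of rank $d$, whose rows are the basic frequencies. We make two assumptions.

**(A)** $V$ attains its minimum at only one point of $\mathbb T^\nu$, and this minimum is non-degenerate. After a shift, $V\ge0$ and $V(\vartheta)=Q(\vartheta)+O(|\vartheta|^3)$ with a positive definite quadratic form $Q$.

**(B)** There are $\gamma,\tau>0$ such that $\operatorname{dist}(n,\Omega\mathbb R^d)\ge\gamma|n|^{-\tau}$ for all $n\in\mathbb Z^\nu\setminus\{0\}$.

Condition (B) forbids very good approximate periods. It holds for almost every $\Omega$. By Liouville's inequality, it holds for every algebraic $\Omega$ such that $\Omega\mathbb R^d$ contains no non-zero integer point. For the frequencies $\mathbb Z^2+\alpha\mathbb Z^2$, that is, for $\Omega x=(x,\alpha x)$, it says that $\alpha$ has finite irrationality measure.

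In dimension one both ends of the spectrum are understood. For Diophantine frequencies the high energy spectrum is absolutely continuous [DS, E1]. Fröhlich, Spencer and Wittwer [FSW] proved localization at low energies for a large sum of two cosines.

In higher dimensions the progress concerns high energies. Karpeshina and Shterenberg constructed a semiaxis of extended states in the plane for the frequencies $\mathbb Z^2+\alpha\mathbb Z^2$, first for $(-\Delta)^l$ with $l\ge2$ [KS1] and then for $l=1$ [KS2]. With Parnovski they treated all dimensions and almost all frequencies [KPS].

Multidimensional localization theorems concern operators on $\mathbb Z^d$. When the phase has several components, the proofs in [BGS, Bo, BK, JLS] discard a set of frequencies which is not described arithmetically. When the phase is one-dimensional, every Diophantine frequency is allowed [E2, CSZ]. In $\mathbb R^2$, localization has been observed experimentally for the eightfold potential (1.2) below [Sb]. We know of no published proof of localization for a non-separable operator (1.1) with $d\ge2$.

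Let $\omega_1^2\le\dots\le\omega_d^2$, $\omega_j>0$, be the eigenvalues of the form $Q(\Omega x)$. Put $e_0=\omega_1+\dots+\omega_d$ and $\kappa=2\omega_1$. Thus $e_0$ and $e_0+\kappa$ are the two lowest levels of the oscillator $-\Delta+Q(\Omega x)$. Our results are as follows.

**Theorem 1.1.** *Assume (A) and (B), and let $0<\delta<\kappa$. There is $\lambda_0=\lambda_0(V,\Omega,\delta)$ such that, for every $\lambda>\lambda_0$ and almost every $\theta$, the following holds.*

1. *The spectrum of $H_\theta$ in $(-\infty,(e_0+\kappa-\delta)\sqrt\lambda\,]$ is pure point.*
2. *The eigenvalues in this interval are simple, and the eigenfunctions decay exponentially.*
3. *If the rows of $\Omega$ are rationally independent, the spectrum begins at $(e_0+o(1))\sqrt\lambda$ as $\lambda\to\infty$. In particular, it meets this interval.*

**Corollary 1.2** (metal–insulator transition).

1. *Let $\vec e_j=(\cos\frac{\pi j}4,\sin\frac{\pi j}4)$ and*
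$$H_\theta=-\Delta+\lambda\sum_{j=0}^3\bigl(1-\cos(\vec e_j\cdot x+\theta_j)\bigr)\quad\text{in }L^2(\mathbb R^2).\tag{1.2}$$
*For every large $\lambda$ and almost every $\theta$, the spectrum begins at $(2+o(1))\sqrt\lambda$ and is pure point below $(4-\delta)\sqrt\lambda$, while the absolutely continuous spectrum contains a semiaxis.*
2. *Let $d\ge2$ and let $V$ satisfy (A). For almost every $\Omega$, almost every $\lambda>\lambda_0$ and almost every $\theta$, the conclusions of Theorem 1.1 hold and the absolutely continuous spectrum contains a semiaxis.*

Theorem 1.1 also covers, for instance, the icosahedral sum of six cosines in $\mathbb R^3$.

Let us describe the method. The wells of the potential are indexed by $n\in\mathbb Z^\nu$, and the depth of the $n$-th well is determined by a point $y+y_n\in\mathbb R^{\nu-d}$. We replace $H_\theta-E$ by a matrix $F(y,E)$ on this lattice. It resembles the fiber matrix of [KS1], with $y$ in the role of the momentum. The $n$-th diagonal entry vanishes when $y+y_n$ lies on an isoenergetic surface, which is a slightly distorted sphere.

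A multiscale procedure needs fewer than $L$ resonant points in a cube of size $L$. For four frequencies in the plane, [KS1] obtains such a bound from convexity. In general convexity is not enough, since a sphere can carry far more than $L$ points $y+y_n$. We therefore use the distortion of the sphere, in three steps.

First, we deduce from Ax's theorem that the classical isoenergetic surfaces contain no algebraic curves. This information survives quantization, because the distortion is polynomially small and tunneling is exponentially small.

Second, we prove by induction that the resonant set of each scale has a small intersection with every complex algebraic curve of bounded degree. By the determinant method, a cube of size $L$ then contains at most $L^{1/100}$ resonant points. This bound in turn yields the estimate on curves at the next scale.

Third, with so few resonant points, double resonances can be removed by resultants, without changing $\Omega$.

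Several ingredients come from earlier work. Cartan estimates for the resonant block are from [BGS, Bo]. The counting argument adapts [BP, PW]; approximate versions appear in [Ha]. Combining point counting with functional transcendence is the strategy of [PZ]. Resultants were used to remove double resonances in [GS] and, at a fixed frequency with a one-dimensional phase, in [CSZ].

The theorem is limited to the lowest oscillator band and does not locate a mobility edge. The high energy half of Corollary 1.2 is quoted from [KS2, KPS].

Section 2 collects the tools, and Section 3 constructs $F$. Section 4 treats the first scales. Sections 5 and 6 contain the induction, and Section 7 completes the proofs. Two technical lemmas are proved in the Appendices.

## 2. Preliminary Remarks

Put $b=\nu-d$ and $h=\lambda^{-1/2}$. We always assume that $h$ is small, and $o(1)$ refers to $h\to0$. Constants $c,C$ depend only on $V,\Omega,\delta$. We use the maximum norm on $\mathbb Z^\nu$ and the Euclidean norm elsewhere, and $y\cdot y=\sum y_j^2$ also for complex $y$. A *cube of radius $N$* is a translate of $\Lambda_N=\{n\in\mathbb Z^\nu:|n|\le N\}$.

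A *curve* is an algebraic subset of $\mathbb C^b$ of pure dimension one; for $b=1$ it is $\mathbb C$. For $S\subset\mathbb C^b$ let $\ell(S)$ be the infimum of $\sum\operatorname{diam}S_j$ over countable covers of $S$. This quantity is subadditive, and $\ell(S)\ge\operatorname{diam}S$ if $S$ is connected.

The *complexity* of a semi-algebraic set is the sum of the degrees of the polynomials describing it. In a fixed dimension, Boolean operations, projections and boundaries increase complexity at most polynomially [BPR]. Sets of bounded complexity have $C^1$ cell decompositions of bounded complexity [vdD]. These bounds do not depend on the coefficients. We also use two published theorems.

**Algebraic lemma** (Yomdin–Gromov, in the form of [BN, Theorem 1]). *A semi-algebraic set $Z\subset[-1,1]^m$ of dimension $k$ and complexity $\beta$ is the union of the images of at most $C\beta^C$ maps $(0,1)^k\to Z$ of $C^r$-norm at most $1$, where $C=C(m,r)$.*

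**Ax's theorem** [Ax]. *If holomorphic germs $f_1,\dots,f_r$ of one variable, $r\ge1$, are linearly independent over $\mathbb Q$ modulo constants, then $\mathbb C(f_1,\dots,f_r,e^{f_1},\dots,e^{f_r})$ has transcendence degree at least $r+1$ over $\mathbb C$.*

**Lemma 2.1** (Cartan estimates). *Given $b$ and $D$, there are $c_0,C_0>0$ such that the following holds for $X\ge1$ and $0<\rho\le1/2$.*

1. *Let $\Gamma$ be a curve of degree at most $D$, and let $f$ be holomorphic with $|f|\le1$ in the ball $B(y_0,r)\subset\mathbb C^b$. If*
$$\ell\{y\in\Gamma\cap B(y_0,r):|f|<e^{-X}\}<c_0r,$$
*then*
$$\ell\{y\in\Gamma\cap B(y_0,c_0r):|f|<\rho^{C_0X}\}\le C_0X\rho^{1/D}r.$$
2. *Let $y_0$ be real, and let $f$ be holomorphic with $|f|\le1$ in $B(y_0,10r)$. If $|f|\ge e^{-X}$ at some real point of $B(y_0,r)$, then the real points of $B(y_0,r)$ with $|f|<\rho^{C_0X}$ have measure at most $C_0X\rho r^b$.*

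The proof is in Appendix 1.

## 3. The Operator on the Lattice of Wells

### 3.1. Operator $F$

Choose a linear map $J:\mathbb R^b\to\mathbb R^\nu$ such that $Q(\Omega x+Jy)=Q(\Omega x)+|y|^2$. Put
$$U(x,y)=h^{-1}V\bigl(\sqrt h(\Omega x+Jy)\bigr),\qquad H(y)=-\Delta+U(\cdot,y)-e_0 .$$
If $\theta=\sqrt h(\Omega x_*+Jy)$, a translation and a dilation turn $H_\theta$ into $\sqrt\lambda\,(H(y)+e_0)$. So we study $H(y)$ for almost every $y$, at energies $E\le E_*:=\kappa-\delta$.

Define $x_n,y_n$ by $2\pi n=\sqrt h(\Omega x_n+Jy_n)$. By periodicity of $V$ and by (B),
$$U(x+x_n,y+y_n)=U(x,y),\qquad |x_n|+|y_n|\asymp|n|/\sqrt h,\qquad |y_n|\ge|n|^{-\tau}\ \ (n\ne0).\tag{3.1}$$
For real $x$ and $|\operatorname{Im}y|\le1$, Taylor's formula gives
$$|U(x,y)-Q(\Omega x)-y\cdot y|\le C\sqrt h\,(|x|+|y|)^3.\tag{3.2}$$

Let $\phi>0$ be the normalized Gaussian ground state of $-\Delta+Q(\Omega x)$. Put $\phi_n=\phi(\cdot+x_n)$ and $g(y)=\sqrt\kappa\,e^{-y\cdot y/2\kappa}$. Define $W(y):\ell^2(\mathbb Z^\nu)\to L^2(\mathbb R^d)$ and $H^+(y)$ by
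$$W(y)\delta_n=g(y+y_n)\phi_n,\qquad W^t(y)=W(\bar y)^*,\qquad H^+=H+WW^t .$$
By (3.1), for $|\operatorname{Im}y|\le1$ the $(n,m)$ entry of the Gram matrix of the vectors $W\delta_n$ is $O(e^{-c|n-m|^2/h})$. Hence $W$ is holomorphic and uniformly bounded in this strip.

**Lemma 3.1.** *Uniformly in real $y$, we have $H(y)\ge-o(1)$ and $H^+(y)\ge\kappa-o(1)$.*

*Proof.* Let $\varrho=h^{-1/10}$, and consider those $n$ for which $s_n:=|y+y_n|^2\le\varrho^2$. The corresponding points $-x_n$ are $c/\sqrt h$ apart. Take a partition $\chi_\infty^2+\sum\chi_n^2=1$ with gradients $O(1/\varrho)$, where $\chi_n=1$ for $|x+x_n|\le\varrho$ and $\chi_n=0$ for $|x+x_n|\ge2\varrho$. The IMS localization formula has error $O(\varrho^{-2})$.

On the support of $\chi_\infty$ we have $U\ge c\varrho^2$ by (A). On the support of $\chi_n$, (3.1) and (3.2) give
$$\langle H\chi_n\psi,\chi_n\psi\rangle\ge(\kappa+s_n-o(1))\|\chi_n\psi\|^2-\kappa|\langle\chi_n\psi,\phi_n\rangle|^2 .$$
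This proves the first bound.

The Gram matrix of the functions $(1-\chi_n)\phi_n$ has norm $o(1)$. Therefore
$$\|W^t\psi\|^2\ge\sum_n\kappa e^{-s_n/\kappa}|\langle\chi_n\psi,\phi_n\rangle|^2-o(1)\|\psi\|^2 .$$
The second bound follows because $s+\kappa e^{-s/\kappa}\ge\kappa$. ∎

Put $\mathcal I=[-1,E_*]$. For $0<\sigma<1/4$ let
$$\mathcal D=\{(y,E)\in\mathbb C^b\times\mathbb C:\ |\operatorname{Im}y|<4\sigma,\ \operatorname{dist}(E,\mathcal I)<4\sigma\}.$$

**Lemma 3.2.** *There are $\sigma>0$, independent of $h$, and a uniformly bounded holomorphic family $F(y,E)$ of operators in $\ell^2(\mathbb Z^\nu)$, $(y,E)\in\mathcal D$, with the following properties.*

1. *$F$ is self-adjoint for real $(y,E)$, and $F(y,E)_{n+k,m+k}=F(y+y_k,E)_{nm}$.*
2. *$|F_{nm}|\le e^{-h^{-1/3}}e^{-2|n-m|}$ for $n\ne m$.*
3. *$f(y,E):=F(y,E)_{00}=e^{-E}-e^{-y\cdot y}+o(1)$ uniformly in $\mathcal D$.*
4. *For real $y$ and $E\in\mathcal I$, there is an injective linear map $\psi\mapsto u$ from the polynomially bounded solutions of $H(y)\psi=E\psi$ to those of $Fu=0$. If $u$ decays exponentially, so does $\psi$.*

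*Proof.* We have $\operatorname{Re}U(x,y)\ge U(x,\operatorname{Re}y)-C|\operatorname{Im}y|^2$. Also, $WW^t$ differs from its value at $\operatorname{Re}y$ by $O(|\operatorname{Im}y|)$. So, for small $\sigma$, Lemma 3.1 gives $\operatorname{Re}(H^+-E)\ge\delta/2$ in $\mathcal D$. Let $G=(H^+-E)^{-1}$.

Let $\varphi$ be a real $1$-Lipschitz function. Conjugation by $e^{a\varphi}$ changes $\operatorname{Re}(-\Delta)$ by $O(a^2)$. It changes $WW^t$ by $O(a)$, because $\phi$ is Gaussian. This gives the Combes–Thomas bound
$$\|e^{a\varphi}Ge^{-a\varphi}\|\le C\qquad(|a|\le c).\tag{3.3}$$

Put $F^0=I-W^tGW$. It has property 1. For $n\ne m$,
$$|F^0_{nm}|\le C|g(y+y_n)g(y+y_m)|e^{-c|x_n-x_m|}\le Ce^{-c|n-m|/\sqrt h}.$$

Write $s=y\cdot y$ and $g=g(y)$. For small $\sigma$ we have $\operatorname{Re}(s+g^2-E)\ge c$ in $\mathcal D$. For bounded $y$, (3.2) gives $(H^+-E)\phi=(s+g^2-E)\phi+O(\sqrt h)$. Hence
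$$\langle G\phi,\phi\rangle=\frac1{s+g^2-E}+o(1),\qquad F^0_{00}=\frac{s-E}{s+g^2-E}+o(1).\tag{3.4}$$
The second relation is uniform in $\mathcal D$, since $F^0_{00}$ and the fraction are both $1+O(|g|^2)$.

The function
$$w(y,E)=\frac{(e^{-E}-e^{-s})(s+g^2-E)}{s-E}$$
is holomorphic and is positive for real arguments. It tends to $e^{-E}$ as $|\operatorname{Re}y|\to\infty$. After decreasing $\sigma$, we have $c\le\operatorname{Re}w\le|w|\le C$ in $\mathcal D$. Let $\mathbf w=\operatorname{diag}w(y+y_n,E)$. Then $F=\mathbf w^{1/2}F^0\mathbf w^{1/2}$ has properties 1–3.

Finally, let $\psi$ be a polynomially bounded solution and $u^0=W^t\psi$. Then $(H^+-E)\psi=Wu^0$. By (3.3), $H^+-E$ is invertible in polynomially weighted $L^2$ spaces, so $\psi=GWu^0$. Thus $\psi\mapsto u^0$ is injective and $F^0u^0=0$. Take $u=\mathbf w^{-1/2}u^0$. If $u$ decays exponentially, then so does $\psi=GWu^0$, by (3.3) and local elliptic estimates. ∎

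Fix $R$ such that $|f|\ge c$ when $|\operatorname{Re}y|\ge R$.

### 3.2. Perturbation Formula for a Single Well

For small $Y\in\mathbb C^b$, let $x(Y)$ be the solution near $0$ of $\Omega^T\nabla V(\Omega x+JY)=0$. Put
$$\vartheta(Y)=\Omega x(Y)+JY,\qquad v(Y)=V(\vartheta(Y)).$$
These functions are holomorphic, $x(Y)=O(|Y|^2)$, and $v(Y)=Y\cdot Y+O(|Y|^3)$. The function $v$ is the classical energy of a well.

**Lemma 3.3.** *For every $p\ge1$ there is a polynomial $\mathcal P$ such that the function $v_h(Y)=v(Y)+h\mathcal P(Y,\sqrt h)$ satisfies*
$$|f(y,E)|\ge c\,|h^{-1}v_h(\sqrt h\,y)-E|-C_ph^p$$
*for $(y,E)\in\mathcal D$ with $|\operatorname{Re}y|\le R+1$.*

*Proof.* Put $Y=\sqrt h\,y$ and $x=h^{-1/2}x(Y)+\zeta$. The shift $h^{-1/2}x(Y)$ is complex and of size $O(\sqrt h)$. We have
$$U=h^{-1}v(Y)+h^{-1}\bigl[V(\vartheta(Y)+\sqrt h\,\Omega\zeta)-V(\vartheta(Y))\bigr].$$
Expand the second term in the variables $(Y,\sqrt h)$. The leading term is $Q(\Omega\zeta)$, and all coefficients are polynomials in $\zeta$. The remainder after order $2p$ is $O(h^p)$ times a fixed power of $1+|\zeta|$.

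The oscillator ground state is simple. So the Rayleigh–Schrödinger procedure up to order $2p$ gives a polynomial $\mathcal P$, and a function $\psi$ equal to $\phi(\zeta)$ times a polynomial in $\zeta$, such that in $L^2(\mathbb R^d)$
$$(H(y)-q)\psi=O(h^p),\qquad\psi=\phi+O(\sqrt h),\qquad q=h^{-1}v(Y)+\mathcal P(Y,\sqrt h).$$

Apply the identity $F^0W^t=W^tG(H-E)$ to $\psi$, and take the component with index $0$. The vector $W^t\psi$ equals $g(y)(1+o(1))\delta_0$ up to $O(e^{-c/h})$. Hence
$$F^0_{00}(1+o(1))=(q-E)\langle G\psi,\phi\rangle+O(h^p).$$
By (3.4), $|\langle G\psi,\phi\rangle|\ge c$. ∎

### 3.3. Resonant Sets

Let $N\ge N_0:=\lceil(\log\frac1h)^{20}\rceil$ and $\mu_N=\frac12+\frac1{\log N}$. Denote by $F_\Pi$ the restriction of $F$ to a cube $\Pi$.

A cube $\Pi$ of radius $N$ is *$\eta$-good* at $(y,E)$ if $F_\Pi$ is invertible and
$$|F_\Pi^{-1}(n,m)|\le\eta\,e^{N^{3/4}-\mu_N|n-m|}\qquad(n,m\in\Pi).$$
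*Good* means $1$-good, and *bad* means not good. By Lemma 3.2 and the Neumann series, $\Pi$ is $\frac18$-good in each of the following cases:

- $|\operatorname{Re}(y+y_n)|\ge R$ for all $n\in\Pi$;
- $N\le h^{-1/4}$ and $|f(y+y_n,E)|\ge e^{-N^{1/2}}$ for all $n\in\Pi$.

A point $n$ is *$N$-regular* at $(y,E)$ if $n+\Lambda_M$ is good for some $M\in[N,2N]$. Otherwise it is *$N$-singular*. At an $N$-regular point, every polynomially bounded $u$ satisfies
$$|u_n|\le Ce^{(2N)^{3/4}}\Bigl(\sup_m|(Fu)_m|+\sum_{|m-n|>N}e^{-|m-n|/2}|u_m|\Bigr).\tag{3.5}$$

Let $D$ be the number given by Lemma 5.1 below; it depends only on $\nu$ and $\tau$. Put $\mathcal Y_N=\{|\operatorname{Im}y|\le\sigma(1+1/\log N)\}$, and let $\mathcal I_N$ be the real $1/N$-neighborhood of $\mathcal I$. We write $\partial_e$ for the derivative in $y$ in the direction $e$.

**Theorem 3.4.** *For small $h$ and all $N\ge N_0$, the following statements hold.*

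**(I$_N$)** *For every real $E$ with $\operatorname{dist}(E,\mathcal I)\le\sigma$ and every curve $\Gamma$ of degree at most $D$,*
$$\ell\{y\in\Gamma\cap\mathcal Y_N:\Lambda_N\text{ is not }\tfrac18\text{-good at }(y,E)\}\le e^{-N^{1/10}}.$$

**(II$_N$)** *Let $a\in\mathbb R^b$ satisfy $|a-y_m|\ge e^{-N^{1/10}}$ for all $|m|\le10N$. For $y\in\mathbb R^b$ outside a set of measure $e^{-N^{1/10}}$, there is no $E\in\mathcal I_N$ for which $0$ is $N$-singular at both $(y,E)$ and $(y+a,E)$.*

**(III$_N$)** *Let $e\in\mathbb R^b$ be a unit vector. For $y\in\mathbb R^b$ outside a set of measure $e^{-N^{1/10}}$, for all $E\in\mathcal I_N$ and all unit vectors $u,u'$ supported in $\Lambda_{10N}$,*
$$\|Fu\|+\|Fu'\|+|\langle\partial_eF\,u,u'\rangle|\ge e^{-N^{3/4}}.$$

Statement (III$_N$) excludes two-dimensional spaces of approximate solutions. Indeed, in such a space one can choose $u'$ orthogonal to $\partial_eF\,u$.

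## 4. Step I

In this section we prove Theorem 3.4 for $N_0\le N\le h^{-1/4}$.

### 4.1. Geometric Considerations

Choose $r_*>0$ so small that $v$ is defined in $B(0,2r_*)$ and satisfies there $|v|\le1/2$ and $\partial_e^2v\ne0$ for every real unit vector $e$.

**Lemma 4.1** (Geometric). *The function $v$ is not constant on any germ of a curve in $B(0,2r_*)$.*

**Corollary 4.2.** *There is $p$ such that, for small $h$, every real $E$ with $\operatorname{dist}(E,\mathcal I)\le\sigma$ and every curve $\Gamma$ of degree at most $D$,*
$$\ell\{y\in\Gamma:\ |\operatorname{Re}y|\le R+1,\ |\operatorname{Im}y|<4\sigma,\ |f(y,E)|<h^p\}\le C\sqrt h .$$

*Proof of the lemma.* Suppose that a non-constant holomorphic germ $Y(t)$ lies in a curve $\Gamma$ and that $v(Y(t))=v_0$. Put $\vartheta(t)=\vartheta(Y(t))$. Let $\mathcal T\subset\mathbb C^\nu$ be the smallest subspace defined over $\mathbb Q$ that contains all the vectors $\vartheta(t)-\vartheta(0)$, and let $r=\dim\mathcal T$. By Ax's theorem,
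$$\operatorname{tr.deg}\mathbb C(\vartheta,e^{i\vartheta})\ge r+1.\tag{4.1}$$

Let $\pi(\Omega x+JY)=Y$ and $k=\dim\pi(\mathcal T)$. Then $k\ge1$. The germ $\vartheta(t)$ lies in the algebraic set $(\vartheta(0)+\mathcal T)\cap\pi^{-1}(\Gamma)$. Hence $\operatorname{tr.deg}\mathbb C(\vartheta)\le r-k+1$.

Since $V$ is a trigonometric polynomial, the equations $V=v_0$ and $\Omega^T\nabla V=0$ are algebraic in $e^{i\vartheta}$. They define an algebraic subset $\mathcal W$ of $\exp i(\vartheta(0)+\mathcal T)$, which is a coset of a subtorus of $(\mathbb C^*)^\nu$. The germ $e^{i\vartheta(t)}$ lies in $\mathcal W$.

Near $\vartheta(0)$, the solutions of $\Omega^T\nabla V=0$ are the points $\vartheta(Y)$. So, near $e^{i\vartheta(0)}$, the set $\mathcal W$ embeds in
$$\{Y\in Y(0)+\pi(\mathcal T):v(Y)=v_0\}.$$
The space $\pi(\mathcal T)$ contains a real unit vector $e$, and $\partial_e^2v\ne0$. Thus this set has dimension at most $k-1$, and so does every component of $\mathcal W$ through $e^{i\vartheta(0)}$. Hence $\operatorname{tr.deg}\mathbb C(e^{i\vartheta})\le k-1$.

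The two bounds add up to $r$, which contradicts (4.1). ∎

*Proof of the corollary.* We claim that there is $X_0\ge1$ such that, for all $|v_0|\le1$ and all curves $\Gamma$ of degree at most $D$,
$$\ell\{Y\in\Gamma\cap B(0,r_*):|v-v_0|<e^{-X_0}\}<c_0r_*.\tag{4.2}$$

If not, take a sequence of counterexamples $\Gamma_j,v_j$ with $X_0=j$. On $\Gamma_j$, each pair of coordinates satisfies a non-zero polynomial equation of degree at most $D$. Normalize the coefficients, and pass to a subsequence along which these polynomials and the numbers $v_j$ converge. The limiting polynomials define an algebraic set $\Gamma_\infty$ of dimension at most one. (For $b=1$ take $\Gamma_\infty=\mathbb C$.)

The sets in (4.2) accumulate only at points of $\Gamma_\infty\cap\overline{B(0,r_*)}$ where $v=\lim v_j$. By Lemma 4.1 there are finitely many such points. So $\ell$ of these sets tends to zero, a contradiction.

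Now let $p=C_0D(X_0+1)$, and take $v_h$ from Lemma 3.3. Since $v_h\to v$ uniformly, (4.2) holds for $v_h$ with $X_0+1$ in place of $X_0$. Apply Lemma 2.1(1) to $v_h-hE$ with $\rho=h^D$. We get $|v_h-hE|\ge h^p$ on $\Gamma\cap B(0,c_0r_*)$, outside a set with $\ell\le Ch$. Substitute $Y=\sqrt h\,y$, which preserves the degree of a curve. Lemma 3.3 then gives $|f|\ge ch^{p-1}-C_ph^p\ge h^p$ outside a set with $\ell\le C\sqrt h$. ∎

### 4.2. Resonant Sets at the First Scales

*Proof of (I$_N$).* Cover $\mathcal Y_N\cap\{|\operatorname{Re}y|\le R\}$ by boundedly many balls of radius $c_0\sigma$. By Corollary 4.2, Lemma 2.1(1) applies to $f/C$ in the concentric balls of radius $\sigma$, with $X=C\log\frac1h\le CN^{1/20}$. Taking $\rho=e^{-N^{2/5}}$ gives
$$\ell\{y\in\Gamma\cap\mathcal Y_N:|f(y,E)|<e^{-N^{1/2}}\}\le CNe^{-N^{2/5}/D}.$$
Apply this to the curves $\Gamma+y_n$, $n\in\Lambda_N$, and sum over $n$. ∎

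*Proof of (II$_N$) and (III$_N$).* By Lemma 3.2(3) and Cauchy's estimates, the equation $f(y,\varepsilon(y))=0$ defines a function $\varepsilon$ on the real ball $|y|^2\le E_*+2\sigma$, and $\varepsilon=|y|^2+o(1)$ in $C^2$. In particular, its Hessian is at least $I$.

Fix $E\in\mathcal I_N$, and call a real point $y$ *resonant* if $|f(y,E)|<e^{-N^{1/2}}$. A resonant point lies in the above ball and satisfies $|\varepsilon(y)-E|\le Ce^{-N^{1/2}}$.

The derivative of $\varepsilon(y+a)-\varepsilon(y)$ in the direction of $a$ is at least $|a|$. Hence
$$\operatorname{meas}\{y:\ y\text{ and }y+a\text{ are resonant for the same }E\}\le Ce^{-N^{1/2}}/|a|.\tag{4.3}$$
If $0$ is $N$-singular at $y$ and at $y+a$, then $y+y_n$ and $y+a+y_m$ are resonant for some $n,m\in\Lambda_N$. Summing (4.3) over $n,m$ gives (II$_N$).

For (III$_N$), remove those $y$ for which two different points $y+y_n$, $n\in\Lambda_{10N}$, are resonant for the same $E$. Remove also those for which $|\partial_e\varepsilon(y+y_n)|<e^{-N^{1/4}}$ for some $n\in\Lambda_{10N}$. By (4.3), (3.1) and convexity, the removed measure is less than $e^{-N^{1/10}}$.

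Suppose that $\|Fu\|,\|Fu'\|<e^{-N^{3/4}}$ at a remaining point $y$. By Lemma 3.2(2), $u$ and $u'$ are within $e^{-N^{2/3}}$ of unimodular multiples of the same $\delta_n$, and $y+y_n$ is resonant. At this point $|\partial_ef|\ge ce^{-N^{1/4}}$. Thus $|\langle\partial_eF\,u,u'\rangle|\ge ce^{-N^{1/4}}$, which proves (III$_N$). ∎

## 5. Preparation for the Induction

### 5.1. Geometric Part. Lattice Points in a Thin Set

**Lemma 5.1.** *There are $D,A,C,L_0$, depending only on $\nu$ and $\tau$, with the following property. Let $L\ge L_0$, and let $\mathcal B\subset\mathbb R^b$ be a semi-algebraic set of complexity at most $\beta$. Suppose that $\ell(\mathcal B\cap\Gamma)\le L^{-A}$ for every curve $\Gamma$ of degree at most $D$. Then, for every $x\in\mathbb R^b$,*
$$\#\{n\in\Lambda_L:x+y_n\in\mathcal B\}\le C\beta^CL^{1/200}.$$

*Proof.* Extend $n\mapsto x+y_n$ to an affine map $\pi:\mathbb R^\nu\to\mathbb R^b$, and let $\mathcal N$ be the set to be counted. We prove the following claim by induction on $k$.

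*For all $\epsilon>0$ and $\beta_0$ one can choose $D,A,C,L_0$ so that $\#(\mathcal N\cap Z)\le C\beta^CL^\epsilon$ for every semi-algebraic $Z\subset[-L,L]^\nu$ of dimension at most $k$ and complexity at most $\beta_0$.*

The lemma is the case $Z=[-L,L]^\nu$. The case $k=0$ is clear. Below, "bounded" means bounded in terms of $\epsilon,\beta_0,\nu,\tau$.

Let $k\ge1$. By cell decomposition and the induction hypothesis, we may assume that $Z$ is the graph of a $C^1$ map over an open set $\mathcal U$ in a coordinate $k$-plane. The points of $\mathcal N\cap Z$ project to distinct integer points of $\mathcal U$. Let $\Phi:\mathcal U\to\mathbb R^b$ be the composition of the graph map with $\pi$. It has bounded complexity. Put
$$\mathcal U_{ij}=\{|\partial_i\Phi_j|>L^{-\tau-2}\},\qquad\mathcal U_0=\mathcal U\setminus\bigcup_{i,j}\mathcal U_{ij}.$$

By the algebraic lemma, $\mathcal U_0$ is covered by boundedly many images of unit cubes under maps with derivatives $O(L)$. On each of them $\Phi$ varies by $O(L^{-\tau-1})$. By (3.1), each contains the projection of at most one point of $\mathcal N\cap Z$.

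Now let $m$ be an integer point of $\mathcal V=\mathcal U_{ij}\cap\Phi^{-1}(\mathcal B)$. Consider the segment of length $2L^{\tau+2-A}$ which starts at $m$ in the $i$-th coordinate direction. Suppose that it lies in $\mathcal V$. Its image under $\Phi$ is then a connected subset of $\mathcal B$ of diameter at least $2L^{-A}$. This image is a one-dimensional semi-algebraic set of bounded complexity, so it lies in a curve of bounded degree. For large $D$ this contradicts the hypothesis.

Thus $m$ is within $2L^{\tau+2-A}$ of $\partial\mathcal V$. This boundary has dimension less than $k$ and complexity at most $C\beta^C$. If $A$ is large, Lemma 8.1 shows that all such $m$ lie on at most $C\beta^CL^{\epsilon/2}$ hypersurfaces of bounded degree in $\mathbb R^k$. The part of $Z$ over each hypersurface has dimension less than $k$ and bounded complexity. Apply the induction hypothesis to it, with $\epsilon/2$ in place of $\epsilon$. ∎

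### 5.2. Analytic Part

From now until the end of Section 6, we take $L>h^{-1/4}$ and assume Theorem 3.4 at all scales from $N_0$ to $L-1$. Put
$$N=\lfloor L^{\delta_1}\rfloor,\qquad N'=\lfloor L^{1/1000}\rfloor,\qquad N''=\lfloor L^{1/50}\rfloor,\qquad r_0=e^{-6N}.$$
The constant $0<\delta_1\le10^{-5}$ is fixed in the next lemma. For small $h$, the three scales exceed $N_0$.

**Lemma 5.2.** *Let $y_0\in\mathcal Y_L$, and let $E_0$ be real with $\operatorname{dist}(E_0,\mathcal I)\le\sigma$. Let $\mathcal X$ be the union of the cubes of radius $N$ in $\Lambda_{12L}$ that are bad at some complex point $(y,E)$ with $|y-y_0|,|E-E_0|\le r_0$. Then*
$$\#\mathcal X\le K:=\lfloor L^{1/100}\rfloor.$$

*Proof.* If the entries of $F_\Pi$ change by at most $e^{-5N}$, an $\eta$-good cube of radius $N$ with $\frac18\le\eta\le1$ remains $2\eta$-good. So a cube counted in $\mathcal X$ is not $\frac12$-good at $(y_0,E_0)$. It therefore contains a point $n$ with $|\operatorname{Re}y_0+y_n|\le R$, and it has the form $n+m+\Lambda_N$ with $|m|\le N$.

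Fix $m$, and cover the real ball $|x|\le R$ by boundedly many small boxes. On each box, replace $F_{m+\Lambda_N}(x+i\operatorname{Im}y_0,E_0)$ by a Taylor polynomial in $x$ of degree $CN$, with error at most $e^{-5N}$. Let $\mathcal B_m$ be the set of $x$ where this polynomial matrix violates the condition defining $\frac14$-good cubes. By Cramer's rule, $\mathcal B_m$ is semi-algebraic of complexity at most $N^C$.

The set $\mathcal B_m$ contains the points $\operatorname{Re}y_0+y_n$ found above. On the other hand, for $x\in\mathc B_m$ the cube $m+\Lambda_N$ is not $\frac18$-good at $(x+i\operatorname{Im}y_0,E_0)$. By (I$_N$), applied to translated curves,
$$\ell(\mathcal B_m\cap\Gamma)\le e^{-N^{1/10}}\le(12L)^{-A}$$
for every curve $\Gamma$ of degree at most $D$. Lemma 5.1 now gives $\#\mathcal X\le N^CL^{1/200}$. Here $C$ does not depend on $\delta_1$, so we may choose $\delta_1<1/(200C)$. ∎

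**Lemma 5.3.** *Let $\Lambda$ be a cube with radius in $[L,12L]$, and let $M=N$ or $M=N'$. Suppose that a set $\mathcal X$ contains all cubes of radius $M$ in $\Lambda$ that are bad at $(y,E)$. Put $\mu'=\mu_M-M^{-1/8}$. Then every $u\in\ell^2(\Lambda)$ satisfies*
$$|u_n|\le\max_{m\in\Lambda}e^{-\mu'|n-m|}\bigl(2e^M|(F_\Lambda u)_m|+1_{\mathcal X}(m)|u_m|\bigr).\tag{5.1}$$

**Corollary 5.4.**

1. *At most $\#\mathcal X$ singular values of $F_\Lambda$ are smaller than $e^{-2M}$.*
2. *If $M=N$, $\#\mathcal X\le K$ and $\|F_\Lambda^{-1}\|\le e^{L^{1/2}}$, then $\Lambda$ is $\frac18$-good.*

*Proof of the lemma.* Let $n\in\Lambda\setminus\mathcal X$. Choose a cube $\Pi\subset\Lambda$ of radius $M$ which contains $(n+\Lambda_M)\cap\Lambda$. It is good. Expressing $u_n$ through $F_\Pi^{-1}$, we get
$$|u_n|\le Ce^{M^{3/4}}\Bigl(\sum_me^{-\mu_M|n-m|}|(F_\Lambda u)_m|+\sum_{|m-n|>M}e^{-\mu_M|n-m|}|u_m|\Bigr).$$
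Since $M\cdot M^{-1/8}\gg M^{3/4}$, it follows that
$$|u_n|\le e^M\max_me^{-\mu'|n-m|}|(F_\Lambda u)_m|+\tfrac12\max_me^{-\mu'|n-m|}|u_m|.$$

Let $\Psi_n$ be the right side of (5.1) plus an arbitrary positive constant, and let $t=\max|u_n|/\Psi_n$. We have $e^{-\mu'|n-m|}\Psi_m\le\Psi_n$. Hence $|u_n|\le\frac{1+t}2\Psi_n$ for $n\notin\mathcal X$, while $|u_n|\le\Psi_n$ on $\mathcal X$. So $t\le1$. ∎

*Proof of the corollary.* If $u$ vanishes on $\mathcal X$, then (5.1) gives $\|u\|\le e^{2M}\|F_\Lambda u\|$. This proves part 1.

For part 2, fix $m\in\Lambda$ and put $u=F_\Lambda^{-1}\delta_m$ and $\mu''=\mu'-N^{-1/8}$. Note that $\mu''\ge\mu_L$. Define
$$\varphi(n)=\mu''\operatorname{meas}\bigl\{t\in[0,|n-m|]:\ \bigl|t-|k-m|\bigr|>2L^{3/5}\text{ for all }k\in\mathcal X\bigr\}.$$
This function is $\mu''$-Lipschitz and vanishes at $m$. It is constant within distance $2L^{3/5}$ of each $k\in\mathcal X$, and $\varphi(n)\ge\mu''|n-m|-4KL^{3/5}$.

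Let $\tilde u=e^\varphi u$. By (5.1),
$$|\tilde u_l|\le2e^N+e^{-L^{3/5}N^{-1/8}}\|\tilde u\|_\infty\qquad\text{if }\operatorname{dist}(l,\mathcal X)\ge L^{3/5}.$$
Moreover,
$$(F_\Lambda\tilde u)_k=\delta_{km}+\sum_lF_{kl}\bigl(1-e^{\varphi(k)-\varphi(l)}\bigr)\tilde u_l .$$
A term of this sum vanishes unless $\operatorname{dist}(l,\mathcal X)\ge L^{3/5}$ or $|k-l|>L^{3/5}$. Therefore
$$\|F_\Lambda\tilde u\|_\infty\le Ce^N+Ce^{-L^{3/5}N^{-1/8}}\|\tilde u\|_\infty .$$
The bound on $F_\Lambda^{-1}$ now gives $\|\tilde u\|_\infty\le e^{2L^{1/2}}$. Since $2L^{1/2}+4KL^{3/5}\ll L^{3/4}$, the cube is $\frac18$-good. ∎

## 6. Induction

### 6.1. Resonant Sets on Algebraic Curves

We prove (I$_L$). Fix $E$, $\Gamma$ and $y_0\in\mathcal Y_L$, and let $\Lambda=\Lambda_L$.

By Lemma 5.2 and Corollary 5.4(1), at most $K$ singular values of $F_\Lambda(y_0,E)$ are below $e^{-2N}$. The singular value decomposition gives a matrix $Z$ of rank at most $K$ and norm at most $1$ such that $\|(F_\Lambda(y_0,E)+Z)^{-1}\|\le e^{2N}$. This bound, multiplied by $2$, persists in $B(y_0,r_0)$. In this ball put
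$$T(y)=F_\Lambda(F_\Lambda+Z)^{-1}=I-Z(F_\Lambda+Z)^{-1}.$$
All but $2K$ singular values of $T$ equal $1$, and $\|T\|\le e^{3N}$. If $F_\Lambda$ is invertible, then $T^{-1}=I+ZF_\Lambda^{-1}$. Hence
$$(1+\|F_\Lambda^{-1}\|)^{-2K}\le|\det T|\le e^{6KN},\qquad\|F_\Lambda^{-1}\|\le2e^{2N+6KN}/|\det T|.\tag{6.1}$$

By (I$_{N'}$), all cubes of radius $N'$ in $\Lambda$ are good on $\Gamma\cap B(y_0,r_0)$, outside a set with
$$\ell\le CL^\nu e^{-(N')^{1/10}}<c_0r_0 .$$
At such points $\|F_\Lambda^{-1}\|\le e^{2N'}$, by Corollary 5.4(1) with $\mathcal X=\emptyset$. So Lemma 2.1(1) applies to $e^{-6KN}\det T$ with $X=L^{1/20}$.

Take $\rho=e^{-L^{1/4}}$. By (6.1), $\|F_\Lambda^{-1}\|\le e^{L^{1/2}}$ on $\Gamma\cap B(y_0,c_0r_0)$, outside a set with $\ell\le Le^{-L^{1/4}/D}$. At these points $\Lambda$ is $\frac18$-good, by Corollary 5.4(2).

The cube $\Lambda$ can fail to be $\frac18$-good only if $|\operatorname{Re}y+y_n|\le R$ for some $n\in\Lambda$. This part of $\mathcal Y_L$ is covered by $CL^\nu r_0^{-2b}$ balls of radius $c_0r_0$. Summing over them gives (I$_L$). ∎

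### 6.2. Eigenvalues of a Cube

Let $y$ be real. By Lemma 3.2 and Cauchy's estimates, $\partial_EF=-e^{-E}I+o(1)$ for $\operatorname{dist}(E,\mathcal I)\le3\sigma$. So the ordered eigenvalues $\xi_j(E)$ of $F_\Lambda(y,E)$ are strictly decreasing bi-Lipschitz functions of real $E$.

Let $\Sigma_\Lambda(y)$ be the set of their zeros, counted with multiplicity. These are the real zeros of $\det F_\Lambda(y,\cdot)$, with the same multiplicities, and they are Lipschitz functions of $y$. For complex $E$ within $2r_0$ of $\mathcal I_L$,
$$\|F_\Lambda(y,E)^{-1}\|\le C/\min\bigl(\operatorname{dist}(E,\Sigma_\Lambda(y)),\,r_0\bigr).\tag{6.2}$$
For real $E$ this is clear. It extends by perturbation when $|\operatorname{Im}E|$ is a small fraction of the minimum in (6.2). For the remaining $E$ it follows from $\mp\operatorname{Im}F_\Lambda\ge c|\operatorname{Im}E|$.

Fix a real $y_0$ and $E_0\in\mathcal I_L$, and put $r=r_0^2$. Take $\mathcal X$ from Lemma 5.2. Call $\Lambda=\Lambda_M$, $L\le M\le12L$, *clean* if $\mathcal X$ does not meet the layer $M-L^{1/2}\le|n|\le M$. Since $KL^{1/2}\ll L$, each of the ranges $[L,2L]$ and $[11L,12L]$ contains the radius of a clean cube. For a clean cube and $|y-y_0|,|E-E_0|\le r_0$, (5.1) gives
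$$\|Fu\|\le e^{2N}\|F_\Lambda u\|+e^{-L^{1/2}/3}\qquad(u\in\ell^2(\Lambda),\ \|u\|=1).\tag{6.3}$$

By Corollary 5.4(1), $\Sigma_\Lambda(y_0)$ has at most $K$ points within $r_0$ of $E_0$. Choose a circle centered at $E_0$, of radius between $r_0/4$ and $r_0/2$, at distance at least $r_0/(8K+8)$ from $\Sigma_\Lambda(y_0)$. By (6.2), $F_\Lambda$ is invertible on this circle for all complex $y\in B(y_0,20r)$.

Let $z_1(y),\dots,z_k(y)$ be the zeros of $\det F_\Lambda(y,\cdot)$ inside the circle. Then $k\le K$ is constant, and
$$P(y,E)=\prod_i(E-z_i(y))$$
is holomorphic in $y\in B(y_0,20r)$. For real $y$ the $z_i$ are real.

**Lemma 6.1.** *Let $e$ be a real unit vector. For real $y$ outside a set of measure $CL^{2\nu}e^{-(N')^{1/10}}$, for all $E\in\mathcal I_{N'}$ and all unit vectors $u,u'$ supported in $\Lambda_{20L}$,*
$$\|Fu\|+\|Fu'\|+|\langle\partial_eF\,u,u'\rangle|\ge e^{-N'}.\tag{6.4}$$

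*Proof.* For each $n\in\Lambda_{20L}$ we require that $y+y_n$ avoid the exceptional set of (III$_{N'}$). We also require that it avoid the exceptional sets of (II$_{N'}$) for $a=y_m$, $10N'<|m|\le40L$. These vectors $a$ are admissible by (3.1).

Suppose that (6.4) fails. By (3.5), $|u_n|,|u'_n|\le e^{-N'/3}$ at every $N'$-regular point. So there is an $N'$-singular point $n_0\in\Lambda_{20L}$. By (II$_{N'}$), all $N'$-singular points of $\Lambda_{20L}$ lie in $n_0+\Lambda_{10N'}$. Restricting $u$ and $u'$ to this cube and normalizing changes them by at most $e^{-N'/4}$. This contradicts (III$_{N'}$) at $y+y_{n_0}$. ∎

The exceptional measure in Lemma 6.1 is $o(r^b)$. Hence every real ball of radius $r$ contains a point where (6.4) holds.

### 6.3. Separation of Eigenvalues

We prove (III$_L$). Take a clean cube $\Lambda$ with radius in $[11L,12L]$, and consider the resultant
$$\mathcal R(y)=\prod_i(\partial_eP)(y,z_i(y)).$$
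It is holomorphic, and $|\mathcal R|\le r^{-K}$ in $B(y_0,10r)$ by Cauchy's estimate.

Let $y$ be real. If two roots coincide, then $\mathcal R(y)=0$, because the roots are Lipschitz in $y$. Otherwise let $u_i$ be the unit null vector of $F_\Lambda(y,z_i)$. Then
$$|\mathcal R|=\prod_i|\partial_ez_i|\prod_{i\ne j}|z_i-z_j|,\qquad|\partial_ez_i|\asymp|\langle\partial_eF\,u_i,u_i\rangle|\le C.\tag{6.5}$$

Choose a real $y_*\in B(y_0,r)$ at which (6.4) holds. Suppose that $|z_i-z_j|<e^{-2N'}$ there for some $i\ne j$. Then $F_\Lambda(y_*,z_i)$ has two eigenvalues of size $O(e^{-2N'})$. In the span of their eigenvectors choose unit vectors $u,u'$ with $u'\perp\partial_eF\,u$. By (6.3), they violate (6.4). So all gaps are at least $e^{-2N'}$.

Taking $u=u'=u_i$ in (6.4) gives $|\partial_ez_i|\ge ce^{-N'}$. Thus $|\mathcal R(y_*)|\ge e^{-3K^2N'}$.

Apply Lemma 2.1(2) to $r^K\mathcal R$, with $X=L^{0.23}$ and $\rho=e^{-L^{1/5}}$. We obtain
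$$|\mathcal R(y)|\ge e^{-L^{0.45}}\quad\text{for real }y\in B(y_0,r)\text{ outside a set of measure }Le^{-L^{1/5}}r^b.\tag{6.6}$$
At these points, (6.5) shows that all $|z_i-z_j|$ and all $|\langle\partial_eF\,u_i,u_i\rangle|$ are at least $e^{-L^{0.46}}$.

Suppose that $u,u'$ violate the inequality in (III$_L$) at such a point, for some real $E$ with $|E-E_0|\le r_0/8$. Then $|E-z_i|\le Ce^{-L^{3/4}}$ for some $i$. The non-zero eigenvalues of $F_\Lambda(y,z_i)$ are at least $ce^{-L^{0.46}}$ in modulus, and its kernel is spanned by $u_i$. So $u$ and $u'$ are within $e^{-L^{0.7}}$ of unimodular multiples of $u_i$. Therefore $|\langle\partial_eF\,u,u'\rangle|\ge\frac12e^{-L^{0.46}}$, a contradiction.

A violation is possible only if $|y+y_n|\le R$ for some $n\in\Lambda_{10L}$. These $y$ are covered by $CL^\nu r^{-b}$ balls of radius $r$, and $\mathcal I_L$ is covered by $C/r_0$ intervals of radius $r_0/8$. Summing the measures in (6.6) gives (III$_L$). ∎

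### 6.4. Double Resonances

We prove (II$_L$). Let $a$ be as in that statement. Carry out the construction of Section 6.2 at $(y_0,E_0)$ and at $(y_0+a,E_0)$, using clean cubes $\Lambda,\Lambda'$ with radii in $[L,2L]$. Denote the roots by $z_i(y)$ and $z'_j(y+a)$. Their resultant
$$\mathcal R(y)=\prod_{i,j}\bigl(z_i(y)-z'_j(y+a)\bigr)$$
is holomorphic and bounded by $1$ in $B(y_0,10r)$.

**Lemma 6.2.** *There is a real $y_*\in B(y_0,r)$ with the following property. For no $E\in\mathcal I_{N''}$ are there unit vectors $u,u'$, supported in $\Lambda_{2L}$, such that*
$$\|F(y_*,E)u\|\le e^{-L^{1/5}},\qquad\|F(y_*+a,E)u'\|\le e^{-L^{1/5}}.\tag{6.7}$$

*Proof.* We consider two cases.

*Case 1: $|a-y_m|\ge e^{-(N'')^{1/10}}$ for all $|m|\le5L$.* Then $a+y_{n'-n}$ is admissible in (II$_{N''}$) for all $n,n'\in\Lambda_{2L}$. Choose $y_*$ so that each $y_*+y_n$ avoids the corresponding exceptional sets; their total measure is $o(r^b)$.

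If (6.7) holds, then by (3.5) some $n\in\Lambda_{2L}$ is $N''$-singular at $(y_*,E)$. Likewise some $n'\in\Lambda_{2L}$ is $N''$-singular at $(y_*+a,E)$. This contradicts the choice of $y_*$.

*Case 2: $a=y_m+a'$ with $|m|\le5L$ and $|a'|<e^{-(N'')^{1/10}}$.* By the assumption on $a$, we have $|a'|\ge e^{-L^{1/10}}$. Put $e=a'/|a'|$, and choose $y_*$ at which (6.4) holds.

Suppose that (6.7) holds. The shift $u''$ of $u'$ by $m$ is supported in $\Lambda_{7L}$ and satisfies $\|F(y_*+a',E)u''\|\le e^{-L^{1/5}}$. Hence $\|F(y_*,E)u''\|\le C|a'|$. By self-adjointness,
$$\bigl|\bigl\langle\bigl(F(y_*+a',E)-F(y_*,E)\bigr)u,u''\bigr\rangle\bigr|\le2e^{-L^{1/5}}.$$
Taylor's formula now gives
$$|\langle\partial_eF\,u,u''\rangle|\le C|a'|+2e^{-L^{1/5}}/|a'|\le C|a'|.$$
Since $(N'')^{1/10}\gg N'$, the pair $u,u''$ violates (6.4). ∎

At the point $y_*$ we have $|z_i-z'_j|\ge e^{-2L^{1/5}}$ for all $i,j$. Otherwise, by (6.3), the two null vectors would satisfy (6.7) with $E=z_i$. Thus $|\mathcal R(y_*)|\ge e^{-L^{0.23}}$, and Lemma 2.1(2) gives (6.6) for this resultant as well.

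Let $y$ satisfy (6.6), and let $E$ be real with $|E-E_0|\le r_0/8$. Then $E$ is at distance at least $\frac12e^{-L^{0.45}}$ from all the $z_i$ or from all the $z'_j$. The other points of $\Sigma_\Lambda(y)$ and $\Sigma_{\Lambda'}(y+a)$ are at distance at least $r_0/8$ from $E$. By (6.2), one of the matrices $F_\Lambda(y,E)$ and $F_{\Lambda'}(y+a,E)$ has an inverse of norm at most $e^{L^{1/2}}$. By Corollary 5.4(2), the corresponding cube is good. So $0$ is $L$-regular at $(y,E)$ or at $(y+a,E)$.

Summing over $y_0$ and $E_0$ as in Section 6.3 gives (II$_L$). This completes the proof of Theorem 3.4. ∎

## 7. Proof of Localization

*Proof of Theorem 1.1.* Apply (II$_N$) with $a=y_m$, $10N<|m|\le20N$, and (III$_N$) with a fixed $e$. By the Borel–Cantelli lemma, almost every $y$ has the following two properties.

- For each $n_0$ and all large $N$, the points $n_0$ and $n_0+m$, $10N<|m|\le20N$, are not both $N$-singular for any $E\in\mathcal I$.
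- The inequality in (III$_N$) holds for all large $N$.

Fix such a $y$. Let $E\in\mathcal I$, and let $u$ be a polynomially bounded solution of $F(y,E)u=0$ with $u_{n_0}\ne0$. By (3.5), $n_0$ is $N$-singular for all large $N$. So the points $n_0+m$, $10N<|m|\le20N$, are $N$-regular, and (3.5) gives $|u_{n_0+m}|\le e^{-N/3}$. Thus $u$ decays exponentially.

By Lemma 3.2(4), every polynomially bounded solution of $H(y)\psi=E\psi$ with $E\in\mathcal I$ decays exponentially. Non-zero polynomially bounded solutions exist for spectrally almost every $E$ [Si1, Section C.5]. Hence the spectral measures of $H(y)$ on $\mathcal I$ are carried by eigenvalues. By Lemma 3.1 there is no spectrum below $\mathcal I$. This proves part 1 and the decay in part 2.

Suppose that an eigenvalue is multiple. Then $Fu=0$ has a two-dimensional space of exponentially decaying solutions. Their restrictions to $\Lambda_{10N}$ satisfy $\|Fu\|\le Ce^{-cN}\|u\|$. This contradicts (III$_N$) for large $N$.

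If the rows of $\Omega$ are rationally independent, then $\{y_n\}$ is dense in $\mathbb R^b$ by Kronecker's theorem. Choose $n$ with $|y+y_n|\le h$. By (3.2), $\|H(y)\phi_n\|=o(1)$. Together with Lemma 3.1, this proves part 3. ∎

*Proof of Corollary 1.2.* For (1.2) we have $Q(\Omega x)=|x|^2$, so $e_0=\kappa=2$. The matrix $\Omega$ is algebraic, its rows are rationally independent, and its range contains no non-zero integer point. Hence Theorem 1.1 applies.

The main theorem of [KS2] includes the following statement. Let $\alpha\in(0,1)$ be a quadratic irrational, and let the potential be a trigonometric polynomial with frequencies in $2\pi(\mathbb Z^2+\alpha\mathbb Z^2)$. Suppose that any two collinear frequencies of the potential are rationally related. Then the absolutely continuous spectrum contains a semiaxis. After a dilation, this applies to (1.2) with $\alpha=1/\sqrt2$, for all $\lambda$ and $\theta$. This proves part 1.

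By [KPS, Theorem 1.1], if $d\ge2$ and finitely many Fourier coefficients are given, the absolutely continuous spectrum contains a semiaxis for almost every $\Omega$. Apply this for each $(\lambda,\theta)$. The property in question defines a Borel set of parameters [Si2]. So part 2 follows from Fubini's theorem and Theorem 1.1. ∎

## 8. Appendices

### Appendix 1. Proof of Lemma 2.1

We use a standard consequence of Jensen's formula and Harnack's inequality. Let $\Phi$ be holomorphic with $|\Phi|\le1$ in the unit disc, and let $|\Phi(t_1)|\ge e^{-X}$ for some $|t_1|\le1/4$. Then $\Phi$ has at most $CX$ zeros in $|t|\le1/2$. Moreover, $|\Phi(t)|\ge\rho^{CX}$ if $|t|\le1/4$ and $t$ is at distance at least $\rho$ from these zeros.

Part 2 follows by applying this on the lines through the given real point and integrating in polar coordinates.

For part 1 we may assume that $y_0=0$ and $r=1$. The set $\Gamma\cap\{|y|=1/2\}$ is semi-algebraic of bounded complexity. Its real dimension is at most one, by the maximum principle. By the algebraic lemma, it is covered by $C/s$ balls of radius $s$ centered on the sphere $|y|=1/2$.

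A random complex linear form $t$ of norm one has modulus at most $2s$ at a given center with probability $O(s^2)$. So, for a suitable small $s=s(b,D)$, some such form satisfies $|t|>s$ on $\Gamma\cap\{|y|=1/2\}$. It maps
$$\Gamma'=\{y\in\Gamma:|y|<1/2,\ |t(y)|<s\}$$
properly to the disc $|t|<s$. Take $c_0=s/4$, so that $\Gamma\cap B(0,c_0)\subset\Gamma'$. We may assume that $\Gamma'$ is not empty. Then $t$ is a branched covering with $k\le D$ sheets.

Let $\Phi(t)$ be the product of the values of $f$ on the fiber over $t$, counted with multiplicity. It is holomorphic, and $|\Phi(t(y))|\le|f(y)|\le1$. By hypothesis, the projection of $\Gamma'\cap\{|f|<e^{-X}\}$ does not cover the disc $|t|\le s/4$. Hence $|\Phi|\ge e^{-DX}$ somewhere in this disc. It follows that $|\Phi|\ge\rho^{CX}$ for $|t|\le s/4$, outside at most $CX$ discs of radius $s\rho$ centered in $|t|\le s/2$.

Each coordinate of $y\in\Gamma'$ is a root of a monic polynomial of degree $k$ whose coefficients are bounded holomorphic functions of $t$. So the part of $\Gamma'$ over one of these discs is covered by $D^b$ sets of diameter $C\rho^{1/D}$. This proves part 1. ∎

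### Appendix 2. The Determinant Method

**Lemma 8.1.** *For $k\ge1$ and $\epsilon>0$ there are $D',A',C$ such that the following holds for large $L$. Let $Z\subset[-L,L]^k$ be a semi-algebraic set of dimension less than $k$ and complexity $\beta$. Then the integer points within $L^{-A'}$ of $Z$ lie on at most $C\beta^CL^\epsilon$ algebraic hypersurfaces of degree at most $D'$.*

*Proof.* For $k=1$ the set $Z$ has at most $C\beta^C$ points, and the claim is clear.

Let $k\ge2$, and let $M=\binom{D'+k}k$ be the number of monomials of degree at most $D'$. Cover $L^{-1}Z$ by $C\beta^C$ charts with $k-1$ parameters and $C^M$-norm at most $1$. Divide the parameter domain of each chart into at most $CL^\epsilon$ cubes of side $s=L^{-\epsilon/k}$.

Take $M$ integer points $m_j$ such that all the points $m_j/L$ are within $L^{-A'}$ of the image of one small cube. Let $\Theta$ be the determinant of the $M$ monomials evaluated at the points $m_j/L$. Moving these points onto the chart changes $\Theta$ by $O(L^{-A'})$.

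Now expand the monomials, as functions of the $k-1$ parameters, by Taylor's formula. In a non-zero term of the expanded determinant, at most $(i+1)^{k-1}$ columns can contribute terms of degree at most $i$, for each $i<M$. Hence every such term has total degree at least $cM^{k/(k-1)}$, where $c=c(k)$. This gives
$$|\Theta|\le Cs^{\,cM^{k/(k-1)}}+CL^{-A'}.$$

If $\Theta\ne0$, then $|\Theta|\ge L^{-D'M}$, because the $m_j$ are integer points. Since $M^{1/(k-1)}/D'\to\infty$ as $D'\to\infty$, we can choose $D'$, and then $A'$, so that this is impossible for large $L$. So all these determinants vanish. Consequently, the integer points associated with one small cube lie on a single hypersurface of degree at most $D'$. ∎
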